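\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pscal}[1]{\left\langle #1 \right\rangle}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\Nneg}{N_{<}}
\newcommand{\Nnp}{N_{\leq}}
\newcommand{\tL}{\widetilde{L}}

\title[Instability of radial excited states]{Instability of all radial excited states of the focusing nonlinear Schr\"odinger equation}
\author{Claude}
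\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every radial, sign-changing standing wave of the equation $i\partial_t\psi=-\Delta\psi-|\psi|^p\psi$ on $\R^d$ is linearly and orbitally unstable. The result holds in every dimension $d\geq2$, for any number of nodes and for every energy-subcritical power. In particular, it covers the mass-subcritical range $p<4/d$, where the groundstate is stable. We join the two self-adjoint blocks of the linearization by a segment of operators and show that, for an excited state, an interior point of the segment has a non-radial kernel. The proof combines the Feynman--Hellmann formula, a sum rule in dimension $d+2$, and an explicit zero mode built from the Wronskian of the excited state with the groundstate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent
This paper concerns the focusing nonlinear Schr\"odinger equation
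\begin{equation}\label{eq:NLS}
    i\partial_t\psi=-\Delta\psi-|\psi|^p\psi\,,\qquad \psi(\cdot,0)\in H^1(\R^d,\C)\,.
\end{equation}
Throughout, $d\geq2$ and the power is energy-subcritical: $p>0$ and $(d-2)p<4$. Up to scaling, its standing waves are the solutions $\psi(x,t)=e^{it}\phi(x)$, where
\begin{equation}\label{eq:phi}
    -\Delta\phi+\phi-|\phi|^p\phi=0\,.
\end{equation}
By a \emph{radial bound state} we mean a non-zero, real-valued, radial solution $\phi\in H^1(\R^d)$ of~\eqref{eq:phi}, which we identify with a function of $r=|x|$. Complex radial solutions differ from real ones by a constant phase. There is exactly one positive radial bound state~\cite{Strauss,BerLio,Kwong}, the \emph{groundstate}, which we denote by $g$. A radial bound state that changes sign is a \emph{radial excited state}. There is one with $k$ nodes for each $k\geq1$, see~\cite{JonKup}.

To a radial bound state $\phi$ we associate the operators
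\begin{equation}\label{eq:Lmu}
    L_\mu:=-\Delta+1-|\phi|^p-\mu Q\,,\qquad Q:=\frac p2|\phi|^p\,,
    \qquad H_\mu:=\begin{pmatrix}0&L_0\\L_\mu&0\end{pmatrix},
\end{equation}
with domains $H^2(\R^d,\C)$ and $H^2(\R^d,\C^2)$, for $\mu\in\R$. Inserting $\psi=e^{it}(\phi+\rho)$ in~\eqref{eq:NLS} and discarding the terms of higher order in $\rho$ gives
\[
    i\partial_t\begin{pmatrix}\Re\rho\\ i\Im\rho\end{pmatrix}
    =H_2\begin{pmatrix}\Re\rho\\ i\Im\rho\end{pmatrix}.
\]
The notation is borrowed from~\cite{ARSV}. The blocks $L_0$ and $L_2$ are often called $L_-$ and $L_+$. We say that $\phi$ is \emph{linearly unstable} if $H_2$ has an eigenvalue with positive imaginary part. We say that $\phi$ is \emph{orbitally stable} if, for every $\epsilon>0$, all solutions that start close enough to $\phi$ in $H^1$ exist for all $t\geq0$ and remain within $H^1$-distance $\epsilon$ of the set $\{e^{i\vartheta}\phi(\cdot-y):\vartheta\in\R,\ y\in\R^d\}$. Otherwise, $\phi$ is \emph{orbitally unstable}.

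The groundstate is orbitally stable for $p<4/d$ by the work of Cazenave and Lions~\cite{CazLio}, and unstable for $p\geq4/d$ by that of Berestycki and Cazenave~\cite{BerCaz} and of Weinstein~\cite{Weinstein}. Much is known about its linearization as well. We refer to~\cite{CGNT} and, for recent progress on embedded eigenvalues, to~\cite{CGP,Kim}.

Excited states have long been expected to be unstable, see for instance~\cite{Cuccagna,CotLeC}. In 1988, Jones~\cite{Jones} and Grillakis~\cite{Grillakis} found a criterion for linear instability in terms of the difference between the Morse indices of $L_2$ and $L_0$. Grillakis deduced that all radial bound states are linearly unstable when $p>4/d$, and their orbital instability follows from a theorem of Georgiev and Ohta~\cite{GeoOht}. For $p=4/d$, every bound state has zero energy and is unstable by the virial identity. These arguments rest on the scaling of the equation. They apply equally to the groundstate, so they cannot extend to $p<4/d$.

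In that range, the index theorems of~\cite{KKS,CPV} leave open the possibility that all the additional negative directions of an excited state are carried by real eigenvalues of $H_2$ of negative energy. Cuccagna~\cite{Cuccagna} proposed a nonlinear mechanism of instability for this situation, under additional spectral hypotheses. For the different family of planar vortex solitons, Mizumachi~\cite{Mizumachi} proved linear instability when the winding number is large. To our knowledge, the instability of radial excited states for general $p<4/d$ has remained open, including for the state with one node in dimensions two and three.

We will use the following classical facts, whose proof is recalled in Section~\ref{sec:prelim}.

\begin{proposition}\label{prop:known}
    Let $\phi$ be a radial bound state.
    \begin{enumerate}[label=(\roman*)]
        \item\label{it:decay} $\phi\in\mathcal C^3(\R^d)$ has finitely many zeros in $r$, and $\phi'/\phi\to-1$ as $r\to\infty$.
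        \item\label{it:monotone} The groundstate is smooth, with $g''(0)<0$ and $g'<0$ on $(0,\infty)$.
        \item\label{it:spectrum} $\sigma_{\rm ess}(L_\mu)=[1,\infty)$ for all $\mu\in\R$. Moreover, $L_0\phi=0$ and $L_2\nabla\phi=0$.
    \end{enumerate}
\end{proposition}

\subsection{Main results}
We show that every radial excited state has an exponentially growing mode which breaks the rotational symmetry. No spectral hypothesis is made, and we do not need to know whether the excited state is unique or nondegenerate.

\begin{theorem}\label{thm:main}
    Let $d\geq2$, $p>0$ with $(d-2)p<4$, and let $\phi$ be a radial excited state. Then $H_2$ has an eigenvalue $i\lambda$ with $0<\lambda\leq\norm{Q}_\infty$. This eigenvalue has at least $d$ linearly independent eigenfunctions that are orthogonal to all radial functions.
\end{theorem}

This completes the classification of radial standing waves by their stability.

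\begin{corollary}\label{cor:orbital}
    Every radial excited state is orbitally unstable. Consequently, a radial bound state $\phi$ is orbitally stable if and only if $\phi=\pm g$ and $p<4/d$.
\end{corollary}

The obstacle in the proof is that $L_0$ is indefinite as soon as $\phi$ changes sign, so that the usual variational description of unstable eigenvalues is lost. The same obstacle is present for the nonlinear Dirac equation. There, Aldunate, Ricaud, Stockmeyer and Van Den Bosch~\cite{ARSV} had the idea of studying the whole families $L_\mu$ and $H_\mu$, $\mu\in[0,2]$, and not only the operators that occur in the linearization. They follow the eigenvalues of $L_\mu$ with the Feynman--Hellmann formula. They then show that, if $L_\mu$ is invertible for all $\mu\in(0,2)$ and the Vakhitov--Kolokolov condition holds, no eigenvalue of $H_\mu$ can reach the imaginary axis through the origin.

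We use their idea in the opposite direction. Let $L_\mu^\ell$ be the radial part of $L_\mu$ in the sector of angular momentum $\ell$. We call $\mu\in(0,2)$ a \emph{crossing} in the sector $\ell$ if $L_\mu^\ell$ is not invertible. Each crossing produces an unstable eigenvalue, and the heart of the paper is the following characterization of the groundstate.

\begin{theorem}\label{thm:crossing}
    A radial bound state has a crossing in some sector $\ell\geq1$ if and only if it changes sign.
\end{theorem}

For $p\geq4/(d-1)$, this follows from Hardy's inequality. For smaller powers, which include the whole mass-subcritical range, the proof has three steps.
\begin{enumerate}[label=\arabic*.]
    \item The sectors $\ell\geq1$ in $\R^d$ are those of the same operator in $\R^{d+2}$. If there is no crossing, a sum rule in $\R^{d+2}$ forces zero modes to have kinetic energy at least $p(d+2)/4$.
    \item This bound fixes the sign in the Feynman--Hellmann formula along a second segment of operators, which joins a multiple of $L_0$ to $L_2+p(1+\kappa)$. It follows that the latter operator is injective for every potential $\kappa\geq0$ with $\sup\kappa<p(d+2)/4$.
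    \item There is such a potential, depending only on $g$, for which $g^{1-p/2}(\phi/g)'$ is a zero mode, whatever the radial bound state $\phi$. Hence $\phi/g$ is constant.
\end{enumerate}
The sum rule in step~1 is the Thomas--Reiche--Kuhn identity, as used for universal eigenvalue inequalities by Harrell and Stubbe~\cite{HarStu}. Stubbe~\cite{Stubbe} combined it with the Feynman--Hellmann formula to prove Lieb--Thirring inequalities. The quotient of two solutions, and weighted Pohozaev functions like the one with which we bound $\kappa$ from below, are familiar from uniqueness proofs for positive solutions~\cite{KabTan,ShiWat}.

Theorem~\ref{thm:crossing} is a statement about the elliptic equation~\eqref{eq:phi}, and it also applies to the nonlinear Klein--Gordon equation. After scaling, a radial standing wave whose frequency is smaller than the mass in absolute value takes the form $e^{i\omega t}\phi$ and solves
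\begin{equation}\label{eq:KG}
    \partial_t^2\psi-\Delta\psi+(1+\omega^2)\psi=|\psi|^p\psi\,.
\end{equation}

\begin{corollary}\label{cor:KG}
    Let $\phi$ be a radial excited state and $\omega\in\R$. The linearization of~\eqref{eq:KG} at $e^{i\omega t}\phi$ has a solution $e^{i\omega t}e^{\lambda t}\rho_0$ with $\lambda>0$ and $0\neq\rho_0\in H^2(\R^d,\C)$.
\end{corollary}

Our results do not address non-radial bound states, nor the behaviour of excited states under radial perturbations only.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} sets up the decomposition in sectors and the passage to dimension $d+2$. In Section~\ref{sec:crossings}, we relate crossings to unstable eigenvalues and deduce Theorem~\ref{thm:main} and the two corollaries from Theorem~\ref{thm:crossing}. Steps~1 and~2 are carried out in Section~\ref{sec:kinetic}, and step~3 in Section~\ref{sec:small}. Section~\ref{sec:large} treats the powers $p\geq4/(d-1)$ and completes the proof of Theorem~\ref{thm:crossing}. The bounds on $\kappa$ are proved in the appendix.

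\section{Preliminaries}\label{sec:prelim}

Since the operators $L_\mu$ are real, we work with real-valued functions unless stated otherwise. Let $M$ be a self-adjoint operator, bounded from below, with $\inf\sigma_{\rm ess}(M)>0$. We write $e_1(M)\leq e_2(M)\leq\dots$ for its minmax levels. We denote by $\Nneg(M)$ and $\Nnp(M)$ the number of its eigenvalues in $(-\infty,0)$ and in $(-\infty,0]$, counted with multiplicity. Both numbers are finite.

\begin{proof}[Proof of Proposition~\ref{prop:known}]
    By elliptic regularity, $\phi$ is of class $\mathcal C^3$, is smooth away from its zeros and vanishes at infinity. The function $y=r^{(d-1)/2}\phi$ solves an equation of the form $y''=(1+o(1))y$ at infinity. By the Poincar\'e--Perron theorem, $y$ has no large zeros and $y'/y\to\pm1$. The limit is $-1$ because $y$ is square integrable. By uniqueness for the radial Cauchy problem, $\phi(0)\neq0$ and the zeros of $\phi$ are simple. This gives~\ref{it:decay}.

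    The function $\frac12(g')^2-\frac12g^2+\frac1{p+2}g^{p+2}$ is non-increasing and tends to zero, hence it is nonnegative. At a critical point of $g$, including $r=0$, we therefore have $g^p>1$, and so $g''<0$. All critical points being strict maxima, the origin is the only one. This is~\ref{it:monotone}.

    Finally, \ref{it:spectrum} follows from Weyl's theorem, from~\eqref{eq:phi} and from its derivative.
\end{proof}

For $\ell\geq1$, set $\tau_\ell:=\ell-1+d/2\geq1$ and define, in $\cH:=L^2((0,\infty),\mathrm dr)$,
\begin{equation}\label{eq:sectors}
    T_\ell:=-\partial_r^2+\frac{\tau_\ell^2-\frac14}{r^2}+1\,,\qquad
    L_\mu^\ell:=T_\ell-|\phi|^p-\mu Q\,.
\end{equation}
These operators are essentially self-adjoint on $\mathcal C_c^\infty(0,\infty)$, their form domain is $H_0^1(0,\infty)$, and their eigenvalues are simple. If $Y$ is a spherical harmonic of degree $\ell$, then $L_\mu$ acts on the functions $r^{-(d-1)/2}u(r)Y(x/r)$ as $L_\mu^\ell$ acts on $u$. See~\cite[Section~X.1]{ReeSim}. For each $\ell\geq1$, there are at least $d$ linearly independent such harmonics.

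The number $\tau_\ell$ is unchanged if $(d,\ell)$ is replaced by $(d+2,\ell-1)$. We therefore set
\[
    D:=d+2\geq4
\]
and let $\tL_\mu$ be the operator in $L^2(\R^D)$ given by the expression~\eqref{eq:Lmu}, with the same radial potential as $L_\mu$. It is unitarily equivalent to a direct sum of the operators $L^\ell_\mu$, $\ell\geq1$, each repeated a finite number of times that does not depend on $\mu$.

\section{Crossings and eigenvalues on the imaginary axis}\label{sec:crossings}

In this section, $\phi$ is any radial bound state and $\ell\geq1$. We first count the crossings, by the argument of~\cite[Section~3]{ARSV}.

\begin{lemma}\label{lem:count}
    The number of crossings in the sector $\ell$ equals $\Nneg(L_2^\ell)-\Nnp(L_0^\ell)$.
\end{lemma}
\begin{proof}
    Each level $e_j(L_\mu^\ell)$ is continuous and non-increasing in $\mu$. Where it is less than $1$, it is a simple eigenvalue. If $u$ is a normalized eigenfunction, the Feynman--Hellmann formula gives
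    \[
        \partial_\mu e_j(L_\mu^\ell)=-\pscal{u,Qu}<0\,,
    \]
    since $Q>0$ almost everywhere. In particular, $\Nnp(L_0^\ell)\leq\Nneg(L_2^\ell)$. The $j$-th level vanishes at most once, and it does so in $(0,2)$ exactly when $\Nnp(L_0^\ell)<j\leq\Nneg(L_2^\ell)$. By simplicity, different levels vanish at different values of $\mu$.
\end{proof}

The next statement is a version of the criterion of Jones and Grillakis~\cite{Jones,Grillakis}. We include a proof, which requires no information on the kernels of $L_0^\ell$ and $L_2^\ell$.

\begin{proposition}\label{prop:criterion}
    If there is a crossing in the sector $\ell$, then there are $\lambda\in(0,\norm{Q}_\infty]$ and $a,b$ in the domain of $T_\ell$, not both zero, such that
    \begin{equation}\label{eq:ab}
        L_0^\ell b=\lambda a\,,\qquad L_2^\ell a=-\lambda b\,.
    \end{equation}
\end{proposition}
\begin{proof}
    Let $P$ be the spectral projector of $L_0^\ell$ on $(-\infty,0]$, let $E$ be its range, and $N:=\dim E$. Let $G\geq0$ be the bounded operator that vanishes on $E$ and inverts $L_0^\ell$ on $E^\perp$. For $\lambda\geq0$, consider in $\cH\oplus E$ the self-adjoint operator
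    \[
        S_\lambda:=\begin{pmatrix}L_2^\ell+\lambda^2G&\lambda\\ \lambda P&-L_0^\ell\end{pmatrix}.
    \]
    It is bounded from below. Its essential spectrum lies in $[1,\infty)$, because $G\geq0$ and $E$ has finite dimension. Its minmax levels are continuous in $\lambda$. By Lemma~\ref{lem:count}, we have $\Nneg(L_2^\ell)\geq N+1$, hence $e_{N+1}(S_0)<0$.

    The vectors $(a,Pa)$ form a subspace of codimension $N$. Writing $a_+:=a-Pa$, the quadratic form of $S_\lambda$ at such a vector equals
    \[
        \pscal{a_+,(L_0^\ell+\lambda^2G)a_+}+2\lambda\norm{Pa}^2-2\pscal{a,Qa}
        \geq2\left(\lambda-\norm{Q}_\infty\right)\norm{a}^2,
    \]
    where we used $z+\lambda^2/z\geq2\lambda$ for $z>0$. Thus $e_{N+1}(S_\lambda)\geq0$ for $\lambda=\norm{Q}_\infty$.

    It follows that $S_\lambda$ has a non-zero vector $(a,c)$ in its kernel for some $\lambda\in(0,\norm Q_\infty]$. Set $b:=c+\lambda Ga$, so that $(a,b)\neq(0,0)$. The first row of the equation reads $L_2^\ell a=-\lambda b$. The second reads $L_0^\ell c=\lambda Pa$, and gives $L_0^\ell b=\lambda Pa+\lambda a_+=\lambda a$.
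\end{proof}

We now take Theorem~\ref{thm:crossing} for granted and derive the instability results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    By Theorem~\ref{thm:crossing} and Proposition~\ref{prop:criterion}, the system~\eqref{eq:ab} has a non-zero solution for some $\ell\geq1$ and $\lambda\in(0,\norm Q_\infty]$. For each non-zero spherical harmonic $Y$ of degree $\ell$, the function $r^{-(d-1)/2}(a,ib)\,Y$ is then an eigenfunction of $H_2$ with eigenvalue $i\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbital}]
    For pure powers, the main theorem of~\cite{GeoOht} states the following. Let $p>0$ with $(d-2)p<4$, and let $\phi\in H^1(\R^d)$ be a non-zero solution of~\eqref{eq:phi}. If $\phi$ is linearly unstable, then it is orbitally unstable. With Theorem~\ref{thm:main}, this proves the first assertion. A radial bound state that does not change sign equals $\pm g$ by~\cite{Kwong}, so the second assertion follows from the results of~\cite{CazLio,BerCaz,Weinstein} quoted in the introduction.
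\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KG}]
    With $\psi=e^{i\omega t}(\phi+\rho)$, the linearized equation is
    \[
        \partial_t^2\rho+2i\omega\partial_t\rho+L_2\Re\rho+iL_0\Im\rho=0\,.
    \]
    Choose a sector $\ell$ with a crossing. For $\rho=e^{\lambda t}r^{-(d-1)/2}(a-ib)Y$, with $Y$ real, the equation becomes
    \begin{equation}\label{eq:abKG}
        (L_0^\ell+\lambda^2)b=2\omega\lambda a\,,\qquad(L_2^\ell+\lambda^2)a=-2\omega\lambda b\,.
    \end{equation}
    We keep $P$, $E$ and $N$ from the proof of Proposition~\ref{prop:criterion}. Let $G_\lambda\geq0$ vanish on $E$ and invert $L_0^\ell+\lambda^2$ on $E^\perp$, and replace $S_\lambda$ by
    \[
        \begin{pmatrix}L_2^\ell+\lambda^2+4\omega^2\lambda^2G_\lambda&2\omega\lambda\\2\omega\lambda P&-L_0^\ell-\lambda^2\end{pmatrix}.
    \]
    Its level $e_{N+1}$ is negative at $\lambda=0$. It is nonnegative for large $\lambda$, since the form is then nonnegative on $\cH\oplus\{0\}$. Hence there is a non-zero vector $(a,c)$ in the kernel for some $\lambda>0$, and $a$ and $b:=c+2\omega\lambda G_\lambda a$ solve~\eqref{eq:abKG}.
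\end{proof}

\section{Lower bound on the kinetic energy of zero modes}\label{sec:kinetic}

Here we work in $\R^D$ and draw the following consequence from the absence of crossings. Equation~\eqref{eq:phi} plays no role in its proof.

\begin{proposition}\label{prop:injective}
    Assume that there is no crossing in any sector $\ell\geq1$. Let $\kappa$ be a measurable function on $\R^D$ with
    \begin{equation}\label{eq:kappa-hyp}
        0\leq\kappa\leq\sup\kappa<\frac{pD}4\,.
    \end{equation}
    Then $\tL_2+p(1+\kappa)$ is injective on $H^2(\R^D)$.
\end{proposition}

We start with the lower bound.

\begin{lemma}\label{lem:kinetic}
    Let $t\in[0,1]$, let $V\in L^\infty(\R^D,\R)$, and set
    \[
        M:=-(1+tp)\Delta+V\,,\qquad R:=p(1-t\Delta)\,.
    \]
    Assume that $\inf\sigma_{\rm ess}(M-R)>0$ and $\Nneg(M-R)\leq\Nnp(M)$. Then
    \[
        \norm{\nabla u}^2\geq\frac{pD}4\norm{u}^2\qquad\text{for all }u\in\ker M\,.
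    \]
\end{lemma}
\begin{proof}
    We first claim that
    \begin{equation}\label{eq:gap}
        \pscal{f,Mf}\leq\pscal{Mf,R^{-1}Mf}\qquad\text{for all }f\in H^2(\R^D)\,.
    \end{equation}
    Let $E$ be the spectral subspace of $M$ for $(-\infty,0]$. Since $R\geq p$, the form of $M-R$ is negative definite on $E$. Hence there is $h\in f+E$ that is orthogonal to $E$ for this form. We have $\pscal{h,(M-R)h}\geq0$, for otherwise the form would be negative definite on a space of dimension $\Nnp(M)+1$. Moreover, $\pscal{h-f,M(h-f)}\leq0$ because $h-f\in E$. These two inequalities give
    \[
        \pscal{f,Mf}\leq2\pscal{h,Mf}-\pscal{h,Mh}
        \leq2\pscal{h,Mf}-\pscal{h,Rh},
    \]
    and~\eqref{eq:gap} follows by completing the square.

    Now let $u\in\ker M$ with $\norm u=1$. Zero lies below the essential spectrum of $M$, so $u$ decays exponentially~\cite[Section~XIII.11]{ReeSim}, and $x_ju\in H^2(\R^D)$ by the equation. We have
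    \[
        M(x_ju)=-2(1+tp)\partial_ju\,,\qquad\pscal{x_ju,M(x_ju)}=1+tp\,.
    \]
    We apply~\eqref{eq:gap} to $f=x_ju$ and sum over $j=1,\dots,D$. With $K:=\norm{\nabla u}^2$, this yields
    \[
        \frac{pD}{4(1+tp)}\leq\int_{\R^D}\frac{|\xi|^2}{1+t|\xi|^2}|\hat u(\xi)|^2\di\xi\leq\frac K{1+tK}\,,
    \]
    where the last step is Jensen's inequality. Rearranging and using $D\geq4$, we find
    \[
        K\geq\frac{pD}4+tpK\left(\frac D4-1\right)\geq\frac{pD}4\,.\qedhere
    \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:injective}]
    Lemma~\ref{lem:count} and the decomposition of $\tL_\mu$ give
    \[
        \Nneg(\tL_2)=\Nnp(\tL_0)=:N\,.
    \]
    For $s\in[0,1]$, we define
    \[
        R_s:=p\bigl(1-(1-s)\Delta\bigr)\,,\qquad M_s:=\tL_2+R_s+sp\kappa\,.
    \]
    This is a self-adjoint analytic family with domain $H^2(\R^D)$, and its endpoints are
    \[
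        M_0=(1+p)\tL_0\,,\qquad M_1=\tL_2+p(1+\kappa)\,.
    \]
    Since $M_s\geq\tL_2+p$, we have
    \begin{equation}\label{eq:N+1}
        e_{N+1}(M_s)\geq p\qquad\text{for all }s\in[0,1]\,.
    \end{equation}
    If $N=0$, we are done. Otherwise, it remains to show that $e_N(M_1)<0$.

    Suppose that $e_N(M_s)=0$ for some $s\in[0,1]$. By~\eqref{eq:N+1} and because $\kappa\geq0$,
    \[
        \Nnp(M_s)=N=\Nneg(\tL_2)\geq\Nneg(M_s-R_s)\,.
    \]
    Lemma~\ref{lem:kinetic} therefore applies with $t=1-s$. Together with~\eqref{eq:kappa-hyp}, it gives
    \[
        \pscal{u,(\partial_sM_s)u}=p\left(\pscal{u,\kappa u}-\norm{\nabla u}^2\right)<0
        \qquad\text{for all }u\in\ker M_s\setminus\{0\}\,.
    \]
    By the Feynman--Hellmann formula for possibly degenerate eigenvalues~\cite[Chapter~VII]{Kato}, each analytic eigenvalue branch that vanishes at $s$ has negative slope there. Consequently, the continuous function $s'\mapsto e_N(M_{s'})$ is positive just to the left of each of its zeros, and negative just to the right.

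    As $e_N(M_0)\leq0$, this function is negative for small $s'>0$. It cannot have a first zero in $(0,1]$, since it would be negative to the left of that zero. Thus $e_N(M_1)<0<e_{N+1}(M_1)$.
\end{proof}

\section{Small powers: an explicit zero mode}\label{sec:small}

We now construct the potential $\kappa$ from the groundstate. Let
\begin{equation}\label{eq:defs}
    m:=-\frac{g'}g\,,\qquad\beta:=g^{-p/2}\,,\qquad\alpha:=m\beta=\frac2p\beta'\,,\qquad\gamma:=\frac\alpha r\,.
\end{equation}
By Proposition~\ref{prop:known}, $\gamma$ extends to a smooth, even and positive function on $\R$. We define $\kappa$ by
\begin{equation}\label{eq:kappa}
    \gamma''+\frac{d+1}r\gamma'=p\kappa\gamma\,,
    \quad\text{or equivalently}\quad
    \alpha''+\frac{d-1}r\alpha'-\frac{d-1}{r^2}\alpha=p\kappa\alpha\,.
\end{equation}

\begin{lemma}\label{lem:zero-mode}
    Let $\phi$ be a radial bound state and
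    \[
        \chi:=\beta\phi'+\alpha\phi=g^{1-p/2}\left(\frac\phi g\right)'.
    \]
    Then, on $(0,\infty)$,
    \begin{equation}\label{eq:chi}
        -\chi''-\frac{d-1}r\chi'+\frac{d-1}{r^2}\chi+\chi-(p+1)|\phi|^p\chi+p(1+\kappa)\chi=0\,.
    \end{equation}
    Moreover,
    \begin{equation}\label{eq:kappa2}
        2p(1+\kappa)\beta=(p+4)\alpha'-p(d-1)\gamma\,.
    \end{equation}
\end{lemma}
\begin{proof}
    Write $\mathcal L:=-\partial_r^2-\frac{d-1}r\partial_r+\frac{d-1}{r^2}+1-(p+1)|\phi|^p$. We use $\mathcal L\phi'=0$, the radial equation $\phi''=-\frac{d-1}r\phi'+(1-|\phi|^p)\phi$ and~\eqref{eq:kappa} to compute
    \begin{align*}
        \mathcal L(\beta\phi')&=-\Bigl(\beta''-\frac{d-1}r\beta'\Bigr)\phi'-2\beta'(1-|\phi|^p)\phi\,,\\
        \mathcal L(\alpha\phi)&=-2\alpha'\phi'-p\kappa\alpha\phi-p\alpha|\phi|^p\phi\,.
    \end{align*}
    Because $2\beta'=p\alpha$, the nonlinear terms cancel in the sum, and
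    \[
        \mathcal L\chi=-A\phi'-p(1+\kappa)\alpha\phi\,,\qquad A:=\frac{p+4}2\alpha'-\frac{p(d-1)}2\gamma\,.
    \]
    The function $A$ does not depend on $\phi$, so we may identify it by taking $\phi=g$. Then $\chi=0$ and $g'=-mg\neq0$, which gives $A=p(1+\kappa)\beta$. This is~\eqref{eq:kappa2}, and~\eqref{eq:chi} follows.
\end{proof}

The next lemma shows that $\kappa$ satisfies~\eqref{eq:kappa-hyp}. It is proved in Appendix~\ref{app:kappa}.

\begin{lemma}\label{lem:kappa}
    Let $p<4/(d-1)$, so that $\delta:=3-\frac12p(d-1)>1$. Then
    \[
        \frac p4\leq\kappa(r)\leq\frac{pD}{4\delta}\qquad\text{for all }r\geq0\,.
    \]
\end{lemma}

\begin{proposition}\label{prop:small}
    If $p<4/(d-1)$, then every radial excited state has a crossing in some sector $\ell\geq1$.
\end{proposition}
\begin{proof}
    Let $\chi$ be as in Lemma~\ref{lem:zero-mode} and set $u(x):=\chi(|x|)/|x|$ on $\R^D$. Since $\phi$ changes sign, $\phi/g$ is not constant, and so $u\neq0$. By~\eqref{eq:chi}, we have $(\tL_2+p(1+\kappa))u=0$ on $\R^D\setminus\{0\}$.

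    The function $u$ is bounded near the origin. To estimate it at infinity, we integrate the equation for the Wronskian of $\phi$ and $g$, and obtain
    \[
        \chi(r)=g(r)^{-1-p/2}\,r^{1-d}\int_r^\infty\left(|\phi|^p-g^p\right)g\phi\,s^{d-1}\di s\,.
    \]
    By Proposition~\ref{prop:known}, both $g$ and $|\phi|$ are of the form $e^{-r+o(r)}$ at infinity. Hence $|\chi(r)|\leq e^{-(1+p/2)r+o(r)}$, and $u\in L^2(\R^D)$.

    As $D\geq4$, the Laplacian is essentially self-adjoint on $\mathcal C_c^\infty(\R^D\setminus\{0\})$, see \cite[Section~X.1]{ReeSim}. The potentials being bounded, it follows that $u\in H^2(\R^D)$ and that $u$ lies in the kernel of $\tL_2+p(1+\kappa)$. In view of Lemma~\ref{lem:kappa} and Proposition~\ref{prop:injective}, there must be a crossing.
\end{proof}

\section{Large powers: comparison of consecutive sectors}\label{sec:large}

\begin{proposition}\label{prop:large}
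    If $p\geq4/(d-1)$, then every radial excited state has a crossing in some sector $\ell\geq1$.
\end{proposition}
\begin{proof}
    For $\ell\geq1$, let
    \[
        \nu_\ell:=\inf_{u\in H^1_0(0,\infty)\setminus\{0\}}\frac{\pscal{u,T_\ell u}}{\pscal{u,|\phi|^pu}}\,.
    \]
    If $\nu_\ell>1$, then $\Nnp(L_0^\ell)=0$. Moreover, $\nu_\ell<1+p$ if and only if $\Nneg(L_2^\ell)\geq1$. By Lemma~\ref{lem:count}, it suffices to find $\ell$ with $1<\nu_\ell<1+p$.

    Hardy's inequality $-\partial_r^2\geq\frac1{4r^2}$ gives $\nu_\ell\geq\tau_\ell^2/\sup(r^2|\phi|^p)$, so $\nu_\ell$ is positive and tends to infinity. It also gives $T_{\ell+1}\leq(\tau_{\ell+1}/\tau_\ell)^2\,T_\ell$. Therefore,
    \begin{equation}\label{eq:ratio}
        \frac{\nu_{\ell+1}}{\nu_\ell}\leq\Bigl(1+\frac2d\Bigr)^2=1+\frac{4(d+1)}{d^2}<1+\frac4{d-1}\leq1+p\,.
    \end{equation}

    Since $\phi$ changes sign and vanishes at infinity, $\phi'$ changes sign too. The zero mode $r^{(d-1)/2}\phi'$ of $L_2^1$ is thus not its lowest eigenfunction, and $\nu_1<1+p$.

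    Let $\ell\geq1$ be the smallest index with $\nu_\ell>1$. If $\ell=1$, we have just seen that $\nu_\ell<1+p$. If $\ell\geq2$, the same bound follows from~\eqref{eq:ratio} and $\nu_{\ell-1}\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
    If $\phi$ changes sign, we apply Proposition~\ref{prop:small} or Proposition~\ref{prop:large}. If $\phi=\pm g$, then the zero mode $r^{(d-1)/2}g'$ of $L_2^1$ has constant sign. Hence $L_2^\ell\geq L_2^1\geq0$ for all $\ell\geq1$, and there is no crossing by Lemma~\ref{lem:count}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:kappa}}\label{app:kappa}

In addition to~\eqref{eq:defs}, we use the notation
\[
    v:=\kappa-\frac p4\,,\qquad w:=\frac{\gamma'}{r\gamma}\,,\qquad h:=\frac mr\,,\qquad\theta:=\frac{(p+2)(d-1)}2=D-\delta\,.
\]
The functions $v$, $w$ and $h$ are smooth on $[0,\infty)$, and $h>0$.

\medskip
\noindent\emph{Boundedness.}
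We have $m\to1$ at infinity, and hence
\[
    m'=g^p-1+m^2-\frac{d-1}rm\longrightarrow0\,.
\]
Thus $\alpha'/\beta=m'+\frac p2m^2\to\frac p2$, while $\gamma/\beta=h\to0$. By~\eqref{eq:kappa2}, $\kappa$ tends to $p/4$. In particular, $\kappa$ is bounded, and we set $\bar\kappa:=\sup\kappa$.

\medskip
\noindent\emph{Two differential equations.}
The definition~\eqref{eq:kappa} is equivalent to
\begin{equation}\label{eq:riccati}
    rw'+Dw+r^2w^2=p\kappa\,.
\end{equation}
It also gives $\alpha''=p\kappa\alpha-(d-1)\gamma'$. We differentiate~\eqref{eq:kappa2} and insert this identity, together with $\beta'=\frac p2\alpha$ and $\gamma'=w\alpha$. The result is
\[
    2p\beta\kappa'=(4p\kappa-p^2)\alpha-4\theta w\alpha\,,
    \quad\text{that is,}\quad v'=2m\Bigl(v-\frac\theta pw\Bigr).
\]
Since $(g^2)'=-2mg^2$, this can be written as
\begin{equation}\label{eq:v}
    (g^2v)'=\frac\theta p\,w\,(g^2)'\,.
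\end{equation}

\medskip
\noindent\emph{Upper bound.}
By~\eqref{eq:riccati}, we have $(r^Dw)'\leq p\bar\kappa r^{D-1}$, and so $w\leq p\bar\kappa/D$. We insert this in~\eqref{eq:v}, use $(g^2)'\leq0$, and integrate from $r$ to infinity. This gives $v(r)\leq\theta\bar\kappa/D$ for all $r$. Taking the supremum and recalling that $D-\theta=\delta>1$, we obtain
\begin{equation}\label{eq:upper}
    \bar\kappa\leq\frac{pD}{4\delta}\qquad\text{and}\qquad w\leq\frac{p^2}{4\delta}<\frac{p^2}4\,.
\end{equation}

\medskip
\noindent\emph{Lower bound.}
Using $\alpha'=\gamma(1+r^2w)$ and $\gamma=h\beta$, we rewrite~\eqref{eq:kappa2} as
\[
    \frac{4v}{p+4}=\frac h{h_*}-1+\frac2p\,rmw\,,
    \qquad\text{where}\quad h_*:=\frac{p(p+4)}{2\bigl(4-p(d-2)\bigr)}>\frac p2\,.
\]
We use this relation to eliminate $w$ from~\eqref{eq:v}. With $\eta:=4\theta/(p+4)>0$ and $F:=r^\eta g^2v$, we find
\begin{equation}\label{eq:F}
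    F'=\theta\,r^{\eta-1}g^2\Bigl(\frac h{h_*}-1\Bigr).
\end{equation}
On the other hand, the logarithmic derivative of $\gamma=h\beta$ gives
\[
    \frac{h'}{rh}=w-\frac p2h\,.
\]
By~\eqref{eq:upper}, the right-hand side is negative wherever $h\geq h_*$. Hence $h$ can cross the level $h_*$ only downwards, and there is $r_*\in[0,\infty]$ such that $h>h_*$ on $(0,r_*)$ and $h\leq h_*$ on $(r_*,\infty)$. By~\eqref{eq:F}, $F$ is non-decreasing on the first interval and non-increasing on the second. As $F$ tends to zero both at the origin and at infinity, we conclude that $F\geq0$. This means that $\kappa\geq p/4$. \qed

\end{document}
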